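\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,titlesec}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\titleformat{\subsubsection}[runin]{\itshape}{\thesubsubsection}{5pt}{}[\ --]
\renewcommand{\thesubsubsection}{(\alph{subsubsection})}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\coker}{coker}
\newcommand{\SKb}{\mathbf{SK}}
\newcommand{\SLb}{\mathbf{SL}}
\newcommand{\GLb}{\mathbf{GL}}
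\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\eps}{\varepsilon}

\title{Specialisation and non-triviality of Suslin's invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wouters defined Suslin's invariant of $\SKb_1(A)$ in positive characteristic by
specialising degree four invariants from characteristic $0$. We prove that his
specialisation map is an isomorphism when $A$ has cube-free index or odd
square-free period. In these cases the group of invariants is cyclic of explicit
order, generated by Suslin's invariant. For an arbitrary central simple algebra
over an arbitrary field, we show that Suslin's invariant is non-zero exactly when
the index is not square-free. This answers a question of Wouters.
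\end{abstract}

\section{Introduction}

Let $A$ be a central simple algebra of index $n$ and period $e$ over a field $k$.
Its reduced Whitehead group is the functor $\SKb_1(A)\colon F\mapsto \SK_1(A_F)$ on
field extensions of $k$. It vanishes for square-free $n$ \cite{Wan}, but not in
general \cite{Pla}. We study the group $I(A)$ of all homomorphisms
\[
 \SK_1(A_F)\longrightarrow H^4(F)/\bigl(K_2(F)\cdot[A]\bigr)
\]
that are natural in $F$. Here $H^4(F)=H^4(F,\mathbb Q/\Z(3))$, with Kato's groups
as $p$-primary part in characteristic $p$.

When $n$ is invertible in $k$, Suslin constructed an element $\rho_A\in I(A)$
\cite{Sus4}. Suppose now that $k$ has characteristic $p>0$. Let $R$ be a Cohen ring
of $k$, with fraction field $K$, and let $B$ be the Azumaya $R$-algebra lifting $A$.
The main theorem of Wouters \cite[Thm.~4.20]{Wou1} provides a
\emph{specialisation map}
\[
 \spe\colon I(B_K)\longrightarrow I(A),
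\]
and Suslin's invariant of $A$ is defined as $\rho_A=\spe(\rho_{B_K})$. That theorem
does not say which invariants are lost under $\spe$, nor which ones are reached.
Injectivity is raised as a problem in \cite[Rem.~5.5]{Wou1}, and is stated without
proof in a remark of \cite[\S2.5]{Wou2}. Wouters also asked whether $\rho_A\ne0$
whenever $n$ has a square factor \cite[Question~5.2]{Wou1}. He called this the
strong form of Suslin's conjecture, the original conjecture \cite{Sus3} being that
$\SKb_1(A)\neq0$ for such $n$.

For an integer $m>0$, write $\overline m$ for $m$ divided by the product of its
distinct prime factors. Put
\[
 t=\gcd(2e,\overline n).
\]

\begin{main}\label{thm:A}
Let $k$ have characteristic $p>0$ and let $\ell$ be a prime, possibly $p$.
\begin{enumerate}[(i)]
\item If $\ell^2\nmid t$, then $\spe$ is bijective on $\ell$-primary components. In
particular, if $t$ is square-free, $\spe$ is an isomorphism between cyclic groups of
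order $t$. This applies to all algebras of cube-free index, and to all algebras of
odd square-free period.
\item If $\ell^2\nmid\ind(A^{\otimes\ell})$, then $\spe$ is surjective on
$\ell$-primary components.
\item For every $A$, the kernel and the cokernel of $\spe$ are killed by
$\overline{\overline n}$.
\end{enumerate}
\end{main}

We deduce this from a description of $I(A)$ that does not depend on the
characteristic. Its first part answers the question of Wouters in full.

\begin{main}\label{thm:B}
Let $k$ be any field and $\ell$ a prime.
\begin{enumerate}[(i)]
\item If $\ell^2\mid n$, then $\rho_A\notin\ell I(A)$. Hence $\rho_A\ne0$ if and
only if $n$ is not square-free.
\item If $\ell^2\nmid\ind(A^{\otimes\ell})$, the $\ell$-primary component of $I(A)$
is generated by that of $\rho_A$ and is killed by $t$.
\item If $t$ is square-free, $I(A)$ is cyclic of order $t$ with generator $\rho_A$.
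\end{enumerate}
\end{main}

For $\ell=2$, Theorem \ref{thm:B}(i) follows from results of Merkurjev \cite{Mer3}
and Suslin on biquaternion algebras, as observed in \cite[\S5.2]{Wou1}. Suslin's
conjecture itself was recently proved by Baek and Merkurjev \cite{BM} for $n$
invertible in $k$; their Remark~3.9 sketches how to remove that assumption. They
show that the generator of $A^1(\SLb_1(A),K_2)$ cannot be represented by reduced
norms. We take from them the focus on this generator, as well as the spectral
sequence of \S\ref{sec:bound}. For invariants with values in $H^4(F)$ itself, rather
than in its quotient, cyclicity was proved by Kahn \cite{Kah} when $n$ is
invertible, after the biquaternion case of Merkurjev \cite{Mer1}.

Section \ref{sec:cycle} sets up the cohomology groups. In Section \ref{sec:obs} we
show that the generator above cannot even be represented by functions $f$ with
$\{f\}\cdot[A]=0$. The tool is Voevodsky's: Milnor operations on a \v Cech simplicial
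scheme \cite{Voe2}. They are available at the characteristic by work of Annala and
Elmanto \cite{AE}. Related computations for algebras of prime degree can be found in
\cite{Shi} and \cite{KM}. Section \ref{sec:spec} relates this obstruction to
$\rho_A$, bounds $I(A)$ from above, and proves the two theorems. Section
\ref{sec:rem} says what is left open, notably the order of $I(A)$ when $t$ is not
square-free.

\subsubsection*{Notations}
The following conventions hold throughout.
\begin{itemize}
\item $G=\SLb_1(A)$, with generic point $\xi$, and $X=\SB(A)$ is the Severi--Brauer
variety.
\item For a $k$-variety $W$, we write $W_s$ for its extension to a separable closure
$k_s$. We fix a splitting of $A$ over $k_s$, and $h$ is the hyperplane class of
$X_s$. Thus $\Pic(X)=e\Z h$.
\item $K_q(F)$ is a Milnor $K$-group if $F$ is a field. The $K$-groups of varieties
and algebras are those of Quillen.
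\item $A^i(W,M)$ is cohomology with coefficients in a cycle module \cite{Ros}.
\item $v_\ell$ is the $\ell$-adic valuation, and $E\{\ell\}$ is the $\ell$-primary
component of a torsion group $E$.
\end{itemize}

\section{Cycle modules}\label{sec:cycle}

This section recalls the objects and the published results that we need.

\subsection{Cohomology groups and invariants}

\subsubsection{Definition}
For a field $F$, put $H^{q+1}(F)=H^{q+2}_{\text{\'et}}(F,\Z(q))=H^{q+1}(F,\mathbb
Q/\Z(q))$. Fix a finite Galois splitting field $L$ of $A$. For $F\supset k$, let
$M^q(F)\subset H^q(F)$ consist of the classes killed by $n$ and by the extension to
$F\otimes_kL$. These groups form a cycle module. Multiplication by $[A]$ is a
morphism of cycle modules $K_*\to M^{*+2}$, whose image we denote by $N_*$. In
characteristic $p$, the same holds over the base $R$, with $[B]$ in place of $[A]$
\cite[\S\S2.2, 4.1 and App.~A]{Wou1}.

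The values of any $\sigma\in I(A)$ are represented by classes that vanish over every
splitting field of $A$. So $\sigma$ takes values in $M^4/N_2$, and $I(A)$ is the group
of invariants considered in \cite{Wou1}.

\subsubsection{Specialisation}
Let $R'\supset R$ be a Cohen ring with fraction field $K'$ and residue field $k'$.
Write $s\colon M^q(K')\to M^q(k')$ for multiplication by $\{p\}$ followed by the
residue map. With a suitable sign, $s$ is a retraction of the lifting map
$M^q(k')\to M^q(K')$, and it preserves $N_*$. The defining property of $\spe$
therefore gives
\begin{equation}\label{eq:sp}
 \spe(\sigma)(a\bmod p)=s(\sigma(a))\qquad\text{for } a\in\SL_1(B\otimes_RR').
\end{equation}
In particular, $\spe$ commutes with extensions of the base field.

\subsubsection{Generic values}
Let $\sigma$ be an invariant (a natural homomorphism) of a smooth connected linear
group $H$, with values in a cycle module $M'$. Its value at the generic point $\xi$
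lies in $A^0(H,M')$ \cite[Lem.~2.1]{Mer1}. If this value is constant, then
$\sigma=0$. Indeed, for $g\in H(F)$ both $\xi$ and $g\xi$ are generic over $k$, so
$\sigma(g)$ vanishes in $M'(F(H))$, into which $M'(F)$ injects.

For $\sigma\in I(A)$, choose $w\in M^4(k(G))$ representing $\sigma(\xi)$. The residues
$\partial_xw$, for $x\in G^{(1)}$, lie in $N_1(k(x))$ and form a cocycle. Its class
defines a homomorphism
\[
 \partial\colon I(A)\longrightarrow A^1(G,N_2).
\]

\subsubsection{Reduction of the index}
We will use the following standard facts.

\begin{lemma}\label{lem:index}
Let $\ell$ be a prime and $a=v_\ell(n)\ge1$.
\begin{enumerate}[(i)]
\item For $0\le b\le a$, there is a finite separable extension $k'/k$ with
$\ind(A_{k'})=\ell^b$ and $v_\ell([k':k])=a-b$.
\item $\overline n$ kills $\SKb_1(A)$, and $v_\ell(\ind A^{\otimes\ell})\le a-1$.
\item If $a\ge2$, then $A$ acquires index $\ell^2$ and period $\ell$ over some
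extension of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a separable splitting field $E$ of degree $n$ and a Galois closure $E'$.
Choose Sylow $\ell$-subgroups $S_E\subset S$ of the Galois groups of $E'/E$ and
$E'/k$. Let $k'$ be the fixed field of an intermediate group of index $\ell^{a-b}$ in
$S$.

(ii) Take $b=1$, and use corestriction and Wang's theorem.

(iii) By (i) we may assume that $n=\ell^2$. Over the function field of
$\SB(A^{\otimes\ell})$, the index of $A$ is $\min_i\ind(A^{\otimes(1+i\ell)})=\ell^2$
\cite{SV}.
\end{proof}

\subsection{$K$-cohomology}

\subsubsection{Chern classes}
For a smooth variety $W$, there are additive Chern classes
$c_j\colon K_1(W)\to A^{j-1}(W,K_j)$ \cite{Gil}. We normalise their signs so that, for
a line bundle $\mathcal L$ with divisor class $z$,
\begin{equation}\label{eq:twist}
 c_j(y\cdot[\mathcal L])=\sum_{i=1}^j\binom{j-1}{i-1}c_i(y)\,z^{j-i}
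\end{equation}
(see \cite{Shi} or \cite[Prop.~6.1]{BM}). On the step $K_1(W)^{(i)}$ of the
topological filtration, $c_{i+1}$ is $\pm\,i!$ times the leading term in the
Brown--Gersten--Quillen (BGQ) spectral sequence \cite[\S3]{Gil}.

\subsubsection{The group $G$}
The group $A^1(G,K_2)$ is infinite cyclic and does not change under field extensions
\cite[Part~II]{GMS}. In the split case it is generated by $c_2(\xi_s)$, where
$\xi_s\in K_1(G_s)$ is the class of the tautological matrix \cite[Thm.~2.7]{Sus2}. Let
$\theta\in A^1(G,K_2)$ be the corresponding generator.

\subsubsection{The product with $X$}
Let $d=\deg A$. There is a vector bundle $\mathcal J$ on $X$ with endomorphism algebra
$A\otimes\mathcal O_X$, which becomes $\mathcal O(1)^d$ on $X_s$. An element
$a\in A_F^\times$ thus defines $a_X\in K_1(X_F)$. Likewise we have a tautological class
$\xi_X\in K_1(G\times X)$, which becomes $\xi_s\cdot[\mathcal O(1)]$ over $k_s$.

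Let $W$ be a smooth variety with a morphism to $X$. By \cite[Thm.~4.2]{Sus2}, the
$K$-cohomology of $G\times W=\SLb(\mathcal J_W)$ is free over that of $W$, on the
products of distinct classes among $c_2(\xi_X),\dots,c_d(\xi_X)$. In particular,
\begin{equation}\label{eq:suslin}
\begin{gathered}
 \CH^q(G\times W)=\CH^q(W),\\
 A^{q-1}(G\times W,K_q)=A^{q-1}(W,K_q)\oplus\bigoplus_{j=2}^dc_j(\xi_X)\cdot\CH^{q-j}(W).
\end{gathered}
\end{equation}
Comparing over $k_s$, we see that $c_2(\xi_X)$ is the pull-back of $\theta$.

\subsection{The \v Cech scheme}

\subsubsection{Motivic cohomology}
We write $H^{a,b}$ for motivic cohomology, with integral coefficients unless others
are indicated. For smooth $W$ one has $H^{2q,q}(W)=\CH^q(W)$ and
$H^{2q-1,q}(W)=A^{q-1}(W,K_q)$. With any coefficients,
\begin{equation}\label{eq:van}
 H^{a,q}(W)=0\qquad\text{for } a>2q.
\end{equation}
Let $\X$ be the simplicial scheme with terms $X^{r+1}$, $r\ge0$. The maps
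$X\to\X\to\operatorname{Spec}k$ give relative groups, with exact sequences
\begin{gather*}
 H^{a,b}(W;\tX)\to H^{a,b}(W)\to H^{a,b}(W\times\X)\to H^{a+1,b}(W;\tX),\\
 H^{a,b}(W;\X/X)\to H^{a,b}(W\times\X)\to H^{a,b}(W\times X)\to H^{a+1,b}(W;\X/X).
\end{gather*}
All these groups can be computed from Bloch's cycle complexes. They therefore have
versions with supports in $W$, localisation sequences and coniveau spectral
sequences, over any base field \cite{Blo}.

The map from $\Z(q)$ to its \'etale version is an isomorphism on Zariski cohomology
sheaves in degrees at most $q+1$ \cite{Voe2,GL}. The \'etale sheaf in degree $q+2$
embeds in its generic stalk (see \cite{GS} for the $p$-part). As $\X$ has the \'etale
cohomology of a point, we obtain for every field $F\supset k$
\begin{equation}\label{eq:BL}
\begin{gathered}
 H^{a,q}(F;\tX)=0\qquad\text{for } a\le q+2,\\
 H^{q+3,q}(F;\tX)=H^{q+2,q}(\X_F)=\ker\bigl[H^{q+1}(F)\to H^{q+1}(F(X))\bigr].
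\end{gathered}
\end{equation}
These identifications respect multiplication by $K_*(F)$.

\subsubsection{The skeletal spectral sequence}
There is a spectral sequence
\begin{equation}\label{eq:skel}
 E_1^{r,m}=H^{m,q}(W\times X^{r+1})\Longrightarrow H^{r+m,q}(W\times\X),
\end{equation}
whose first differential is the \v Cech differential $\check d$. The columns $r\ge1$
compute the cohomology of $\X/X$. Let $h_0,\dots,h_r$ be the hyperplane classes of
$X_s^{r+1}$. The first projection $X^{r+1}\to X$ is an iterated projective bundle, with
relative hyperplane classes $x_i$ that become $h_i-h_{i-1}$ over $k_s$. Hence the
normalised $r$-th column is free over $H^{*,*}(W\times X)$ on the monomials in
$x_1,\dots,x_r$ with all exponents between $1$ and $d-1$. It vanishes for $r>q$, so the
spectral sequence converges.

\begin{lemma}\label{lem:rel}
There is a class $\tilde\delta\in H^{3,1}(k;\X/X)$ with leading term $x_1$. For
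$q=0,1,2$ and any $F\supset k$, multiplication by $\tilde\delta$ is an isomorphism
$K_q(F)\to H^{q+3,q+1}(F;\X/X)$.
\end{lemma}

\begin{proof}
A monomial of degree $i\ge r\ge1$ in the $r$-th column contributes the group
$H^{q+3-r-2i,\,q+1-i}(X_F)$. Motivic cohomology vanishes in negative weights, and is
known in weights $0$ and $1$. This leaves only $i=r=1$, with the group
$H^{q,q}(X_F)=A^0(X_F,K_q)$. The latter equals $K_q(F)$; for $q=2$ see
\cite[Cor.~5.6]{Sus1}. So the leading term embeds $H^{q+3,q+1}(F;\X/X)$ in
$K_q(F)\,x_1$. For $q=0$ there are no further columns, so $\tilde\delta$ exists. Its
multiples then fill $K_q(F)\,x_1$.
\end{proof}

Let $\delta\in H^{3,1}(\X)$ be the image of $\tilde\delta$. It generates this group,
because $H^{3,1}(X)=0$. By \eqref{eq:BL} and Amitsur's theorem, $\delta$ corresponds
to a generator of the cyclic group $\Z\cdot[A]$. The lemma for $q=2$ shows that
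restriction from $\X$ to $X$ induces an injection
\begin{equation}\label{eq:j}
 j\colon \ker\bigl[H^4(F)\to H^4(F(X))\bigr]\big/\bigl(K_2(F)\cdot[A]\bigr)
 \hookrightarrow A^2(X_F,K_3).
\end{equation}

\subsubsection{Suslin's invariant}
Let $a\in G(F)$. Then $c_1(a_X)=\Nrd(a)$ and $c_2(a_X)=a^*\theta$ are trivial, so
$a_X\in K_1(X_F)^{(2)}$. Since $A^0(X_F,K_2)=K_2(F)$, no BGQ differential hits
$A^2(X_F,K_3)$. So $a_X$ has a well-defined leading term $\tau(a)\in A^2(X_F,K_3)$, and
\begin{equation}\label{eq:tau}
 c_3(a_X)=\pm2\tau(a).
\end{equation}
This holds in every characteristic, and $\tau$ factors through $\SKb_1(A)$.

In characteristic $0$, Suslin's invariant is characterised, up to a sign convention, by
$j\circ\rho_A=\tau$ (\cite[\S3]{Sus4}; see also \cite{Kah}). If $A=M_m(D)$, restriction
to a linear subvariety $\SB(D)\subset X$ shows that $\rho_A=\rho_D$. By \eqref{eq:sp},
the same is true in characteristic $p$. Thus $\rho_A$ depends only on $[A]$ and commutes
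with extensions of $k$.

\section{The obstruction}\label{sec:obs}

In this section, $k$ is any field, $\ell$ is an odd prime, and $A$ is a division algebra
of degree $n=\ell^2$ and period $\ell$. We prove the following result.

\begin{thm}\label{thm:obs}
The class $\theta\cdot[A]\in A^1(G,N_2)$ is non-zero.
\end{thm}

\subsection{The strategy}

Since $\ell\delta=0$, we can choose $\eta\in H^{2,1}(\X,\Fl)$ with integral Bockstein
$\delta$. We examine the product $\theta\eta\in H^{5,3}(G\times\X,\Fl)$.
\begin{enumerate}[(i)]
\item If $\theta\cdot[A]=0$, then $\theta\eta$ comes from $G$. By \eqref{eq:van}, it is
then killed by the composite $Q_2Q_1$ of two Milnor operations.
\item We compute the leading term of $Q_2Q_1(\theta\eta)$ in \eqref{eq:skel}. It gives a
non-zero class in the cohomology of the Hopf algebra $\Fl[x]/(x^{n})$.
\end{enumerate}

\subsection{Basic objects}

\subsubsection{Steenrod operations}
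Motivic cohomology modulo $\ell$ carries the Bockstein $\beta$ and stable operations
$P^i$ of bidegree $(2i(\ell-1),i(\ell-1))$. They satisfy the classical Adem relations
and Cartan formula, also on simplicial schemes. On smooth varieties, $P^i$ is the
$\ell$-th power on $H^{2i,i}$, and it vanishes on $H^{a,b}$ when $i>a-b$ and $i\ge b$.
See \cite{Voe1,HKO} if $\ell$ is invertible in $k$, and \cite[Thm.~1.1 and \S3]{AE}
otherwise.

As in topology, it follows that
\[
 Q_1=P^1\beta-\beta P^1\qquad\text{and}\qquad Q_2=P^\ell Q_1-Q_1P^\ell
\]
are derivations. The bidegree of $Q_i$ is $(2\ell^i-1,\ell^i-1)$.

\begin{lemma}\label{lem:chern}
Let $W$ be smooth and quasi-projective, $y\in K_1(W)$ and $j\ge2$. Modulo $\ell$,
\[
 P^ic_j(y)=\binom{j-1}{i}c_{j+i(\ell-1)}(y).
\]
\end{lemma}

\begin{proof}
By Jouanolou's device, we may assume that $y$ is pulled back from the tautological class
on some large $\GLb_r$. For $2\le m\le r$, the group $H^{2m-1,m}(\GLb_r,\Fl)$ has basis
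$c_m$ \cite{Sus2}. So the formula holds with some universal coefficient. To find it,
take $y=\{z\}\cdot[\mathcal O(1)]$ on the product of $\mathbb G_m$ with a large
projective space, $z$ being the coordinate of $\mathbb G_m$. Then $c_j(y)=\{z\}h^{j-1}$
by \eqref{eq:twist}, and we apply the Cartan formula.
\end{proof}

\subsubsection{The complex of rational cycles}
Put
\[
 S^r=\CH^*(X_s^{r+1})/\ell=\Fl[h_0,\dots,h_r]/(h_0^n,\dots,h_r^n).
\]
Since $A$ is a division algebra of $\ell$-primary degree, every cycle of positive
codimension on $X$ has degree divisible by $\ell$ \cite[Prop.~2.1.1]{Kar}. By the
projective bundle theorem, the image of $\CH^*(X^{r+1})$ in $S^r$ is therefore
\[
 C^r=\Fl[x_1,\dots,x_r]/(x_1^n,\dots,x_r^n),\qquad x_i=h_i-h_{i-1}.
\]
With the differential $\check d$, this is the cobar complex of the Hopf algebra
$\Fl[x]/(x^{\ell^2})$, with $x$ primitive. Its cohomology ring is well known
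\cite[I.4.27]{Jan}:
\begin{equation}\label{eq:ring}
 H^*(C)=\Lambda(\lambda_0,\lambda_1)\otimes\Fl[\mu_1,\mu_2].
\end{equation}
Here $\lambda_i\in H^1(C)$ is the class of $x_1^{\ell^i}$. The classes
$\mu_1,\mu_2\in H^2(C)$ are those of $\phi(x_1,x_2)$ and $\phi(x_1,x_2)^\ell$, where
\[
 \phi(x_1,x_2)=\bigl((x_1+x_2)^\ell-x_1^\ell-x_2^\ell\bigr)/\ell .
\]
The complex is graded by polynomial degree. The classes
$\lambda_0,\lambda_1,\mu_1,\mu_2$ have polynomial degrees $1,\ell,\ell,\ell^2$.

By \eqref{eq:van}, the top row of \eqref{eq:skel} is $m=2q$. The edge map, followed by
extension to $k_s$, gives
\[
 \eps\colon H^{2q+r,q}(\X,\Fl)\longrightarrow H^r(C),
\]
with values of polynomial degree $q$. By construction, $\eps(\delta)=\lambda_0$.

\subsubsection{The version for $G$}
We use the subscript ``red'' for the kernel of the restriction to the unit of $G$. By
\eqref{eq:suslin}, the reduced part of \eqref{eq:skel} for $W=G$ has top row $m=2q-1$.
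This holds integrally and modulo $\ell$, and the top row modulo $\ell$ is the reduction
of the integral one.

Over $k_s$, the $r$-th term of that row is free on $c_2(\xi_s),\dots,c_n(\xi_s)$ over
$S^r$. Introduce a variable $u$ with $u^n=0$. We identify this term with $S^r[u]/S^r$ by
\[
 c_j(\xi_s)\cdot g\longmapsto(-u)^{j-1}g\qquad(g\in S^r),
\]
and similarly with integral coefficients. The face maps fix $u$. By \eqref{eq:twist},
the class $c_j(\xi_X)$ corresponds to $(h_0-u)^{j-1}$.

Let $C_+^r=C^r[h_0-u]$. This is a copy of $C^{r+1}$ in the variables
$u,h_0,\dots,h_r$, and $C_+^r\cap S^r=C^r$. By \eqref{eq:suslin}, the classes defined
over $k$ form the subcomplex $C_+/C$.

The substitution $g\mapsto g(u,u,h_0,\dots,h_{r-1})$ is a contracting homotopy of $C_+$
onto its constants. So the connecting map
\[
 H^r(C_+/C)\longrightarrow H^{r+1}(C)
\]
is an isomorphism of right $H^*(C)$-modules. For a cocycle $g\in C^{r+1}$, it sends the
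class of $g(u,h_0,\dots,h_r)$ to that of $g$. Composing it with the edge map, we get
\[
 \eps_G\colon H_\red^{2q+r-1,q}(G\times\X,\Fl)\longrightarrow H^{r+1}(C).
\]

\begin{lemma}\label{lem:edge}
The maps $\eps$ and $\eps_G$ have the following properties.
\begin{enumerate}[(i)]
\item $\eps_G(yz)=\pm\eps_G(y)\eps(z)$ whenever $\eps_G(y)$ and $\eps(z)$ are defined.
\item They commute with the $P^i$, acting on $C$ by the total operation
$h_m\mapsto h_m+h_m^\ell$.
\item Let $y\in H^{2q,q}(\X,\Fl)$, and let $y_0$ be an integral lift of its restriction
to $X$. Then $\eps(\beta y)$ is represented by $\pm\check d(y_0)/\ell$, computed over
$k_s$. The same holds for $y\in H_\red^{2q-1,q}(G\times\X,\Fl)$, with $y_0$ on $G\times X$
and the representative in $C_+^1/C^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spectral sequence \eqref{eq:skel} is multiplicative, which gives (i).

It is also compatible with stable operations. By Lemma \ref{lem:chern} and the Cartan
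formula, the $P^i$ act on $S^r[u]/S^r$ as if $u$ were a divisor class. This gives (ii).

For (iii), work in the double complex of cycle complexes. Lift $y$ to an integral
cochain whose component in column $0$ is a cocycle representing $y_0$. Its total
differential is $\ell b$, where $b$ represents the Bockstein of $y$. The component of
$b$ in column $0$ is zero. Its component $b_1$ in column $1$ is a cocycle with
$\ell[b_1]=\pm\check d(y_0)$. Over $k_s$ the groups concerned are torsion-free, so we
can divide by $\ell$.
\end{proof}

\subsection{The computation}

\begin{prop}\label{prop:notG}
The class $\theta\eta$ is not in the image of
$H^{5,3}(G,\Fl)\to H^{5,3}(G\times\X,\Fl)$.
\end{prop}

\begin{proof}
The operation $Q_2Q_1$ maps $H^{5,3}$ to $H^{2q+1,q}$ with $q=\ell^2+\ell+1$. By
\eqref{eq:van}, it is enough to show that $Q_2Q_1(\theta\eta)\ne0$.

We begin with $\eta$. Its restriction to $X$ lifts to some $z\in\Pic(X)=\ell\Z h$, and
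$z^\ell$ lifts the restriction of $P^1\eta$. Over $k_s$, the class $z^\ell$ is divisible
by $\ell^2$. So $\eps(\beta P^1\eta)=0$ by Lemma \ref{lem:edge}(iii), and
\[
 \eps(Q_1\eta)=P^1\eps(\delta)=\lambda_1 .
\]
By \eqref{eq:ring}, $H^1(C)$ vanishes in polynomial degree $\ell^2$, and $H^2(C)$
vanishes in polynomial degree $\ell^2+\ell-1$. Therefore
\[
 \eps(Q_2\eta)=0\qquad\text{and}\qquad\eps(Q_2Q_1\eta)=0 .
\]

We turn to $\theta$. As it is integral, $Q_1\theta=-\beta P^1\theta$. By Lemma
\ref{lem:chern}, the restriction of $P^1\theta$ to $G\times X$ has the integral lift
$c_{\ell+1}(\xi_X)$. This lift corresponds to $(h_0-u)^\ell$. Modulo polynomials not
involving $u$, its \v Cech differential is
\[
 (h_1-u)^\ell-(h_0-u)^\ell\equiv\ell\,\phi(h_0-u,\,h_1-h_0).
\]
Lemma \ref{lem:edge}(iii) gives $\eps_G(Q_1\theta)=\pm\mu_1$. Since $\theta$ has bidegree
$(3,2)$, we have $P^\ell\theta=0$ and so $Q_2\theta=P^\ell Q_1\theta$. The polynomial
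$\phi$ has degree $\ell$, so $P^\ell\phi=\phi^\ell$. Thus
\[
 \eps_G(Q_2\theta)=\pm\mu_2 .
\]
Finally, $Q_2Q_1\theta=0$ by \eqref{eq:van} applied to $G$.

As $Q_1$ and $Q_2$ are derivations, we obtain
\[
 Q_2Q_1(\theta\eta)=\pm Q_1\theta\cdot Q_2\eta\pm Q_2\theta\cdot Q_1\eta
 \pm\theta\cdot Q_2Q_1\eta .
\]
By Lemma \ref{lem:edge}(i), the image of this class under $\eps_G$ is
$\pm\mu_2\lambda_1$. It is non-zero by \eqref{eq:ring}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Suppose that $\theta\cdot[A]=0$. After subtracting the coboundary of an element of
$K_2(k(G))$, we can represent $\theta$ by a cocycle $(f_x)_{x\in G^{(1)}}$ such that
\[
 \{f_x\}\cdot[A]=0\ \text{ in } H^3(k(x))\quad\text{for all } x .
\]
Let $D\subset G$ be its support. The cocycle is an element
$\tilde\theta\in H^{3,2}_D(G)$ above $\theta$. Let $\tilde\eta\in H^{3,1}(k;\tX,\Fl)$ be
the image of $\eta$. We claim that
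\[
 \tilde\theta\tilde\eta=0\quad\text{in } H^{6,3}_D(G;\tX,\Fl).
\]

In the coniveau spectral sequence, a point $x\in D$ of codimension $c$ in $G$ contributes
the group $H^{6-2c,3-c}(k(x);\tX,\Fl)$. By \eqref{eq:BL}, this group vanishes for
$c\ge2$. For $c=1$, again by \eqref{eq:BL}, the integral Bockstein embeds it in
$H^3(k(x))$. The component of $\tilde\theta\tilde\eta$ at such a point is
$\pm\{f_x\}\tilde\eta$, with Bockstein $\pm\{f_x\}\delta=0$. This proves the claim.

Forgetting the support, we see that $\theta\eta$ maps to zero in $H^{6,3}(G;\tX,\Fl)$. So
it comes from $G$, contrary to Proposition \ref{prop:notG}.
\end{proof}

\section{The specialisation}\label{sec:spec}

We return to an arbitrary central simple algebra $A$. We may assume that $A$ is not
split.

\subsection{The boundary of Suslin's invariant}

\begin{prop}\label{prop:boundary}
If $n$ is odd, then $\partial\rho_A$ and $\theta\cdot[A]$ generate the same subgroup of
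$A^1(G,N_2)$.
\end{prop}

\begin{proof}
\emph{Characteristic $0$.} By \eqref{eq:BL}, \eqref{eq:j} and \eqref{eq:tau}, the value
$\pm2\rho_A(\xi)$ is represented by a class $w\in H^{5,3}(\X_{k(G)})$ whose restriction to
$X_{k(G)}$ is $c_3(\xi_X)$. Choose a divisor $D\subset G$, with complement $U$, such that
$w$ extends to $U\times\X$ and agrees with $c_3(\xi_X)$ on $U\times X$.

Choose cocycles for these two classes, and a cochain on $U\times X$ bounding their
difference. Together they define a class
\[
 b\in H^{6,3}_D(G;\X/X).
\]
Up to sign, $b$ maps to the boundary of $w$ in $H^{6,3}_D(G\times\X)$, and to the boundary
of $c_3(\xi_X)$ in $H^{6,3}(G;\X/X)$.

At a generic point $x$ of $D$, the class $b$ gives an element of $H^{4,2}(k(x);\X/X)$. By
Lemma \ref{lem:rel}, this element is $\{f_x\}\tilde\delta$ for some $f_x\in k(x)^\times$.
Motivic and \'etale residues are compatible, so the first property of $b$ gives, with a
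sign independent of $x$,
\begin{equation}\label{eq:res}
 \partial_xw=\pm\{f_x\}\,\delta .
\end{equation}

Now consider the component of $b$ in column $1$, an element of $H^{5,3}_D(G\times X^2)$.
By the second property of $b$, forgetting the support yields $\pm\check d\,c_3(\xi_X)$.
Over $k_s$ we have $c_3(\xi_X)=c_3(\xi_s)+2\theta h$, and therefore
\[
 \check d\,c_3(\xi_X)=2\theta\,(h_1-h_0).
\]
Take the coefficient of $h_1$ in the projective bundle decomposition over $k_s$. We obtain
an element of $H^{3,2}_{D_s}(G_s)$ with generic values $f_x$ and with image $\pm2\theta$.
Thus $(f_x)$ is a cocycle of class $\pm2\theta$ over $k_s$, and hence over $k$.

By \eqref{eq:res}, $2\,\partial\rho_A=\pm2\,\theta\cdot\delta$. This suffices, because
$A^1(G,N_2)$ is killed by the odd number $e$ and $\delta$ generates $\Z\cdot[A]$.

\medskip
\emph{Characteristic $p$.} The smooth $R$-scheme $\SLb_1(B)$ has special fibre $G$; call
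its generic fibre $G'$. For a cycle module over $R$, multiply by $\{p\}$ and apply Rost's
boundary map \cite[\S3]{Ros}. Up to sign, this is a morphism $s$ from the Gersten complex
of $G'$ to that of $G$. It is natural in the cycle module, so it commutes with
$K_*\to N_*\subset M^{*+2}$.

Complete the local ring of $\SLb_1(B)$ at the generic point of $G$. The result is a Cohen
ring with residue field $k(G)$. By \eqref{eq:sp}, if $w$ represents the generic value of
$\rho_{B_K}$, then $s(w)$ represents that of $\rho_A$. Hence
\[
 \partial\rho_A=\pm s(\partial\rho_{B_K}).
\]

It remains to see that $s\colon A^1(G',K_2)\to A^1(G,K_2)$ sends a generator to a
generator. After an unramified extension of $R$, we may assume that $B$ is split. The
generators are then the leading terms of the tautological classes in $K_1$. In Quillen's
$K$-theory, multiplication by $\{p\}$ followed by the localisation boundary preserves the
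filtration by codimension of support. It induces $s$ on the BGQ spectral sequences. For
$y\in K_1(\SLb_1(B))$, it sends $y|_{G'}$ to $\pm y|_G$. Taking for $y$ the tautological
class finishes the proof.
\end{proof}

\begin{rem}
If $k$ has positive characteristic prime to $n$, the first half of the proof also applies
to the invariant as Suslin originally defined it.
\end{rem}

\subsection{Bounding the group of invariants}\label{sec:bound}

The groups $A^i(X_F,K_*)$ form a cycle module for each $i$ \cite[\S7]{Ros}. Let $J(A)$ be
the group of invariants of $\SKb_1(A)$ with values in $A^2(X_F,K_3)$. It is killed by
$\overline n$, and $j$ embeds $I(A)$ in it. It contains $\tau$ and the invariant
$\gamma\colon a\mapsto c_3(a_X)$. By \eqref{eq:tau}, $\gamma=\pm2\tau$.

\begin{lemma}\label{lem:period}
We have $e\gamma=0$.
\end{lemma}

\begin{proof}
Since $eh\in\Pic(X)$, the formula
\[
 \sigma(a)=e\,c_3(a_X)-(eh)\cdot c_2(a_X)
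\]
defines an invariant of $\GLb_1(A)$. It restricts to $e\gamma$ on $G$. Over a splitting
field, $a_X=\{\Nrd a\}\cdot[\mathcal O(1)]$, so $\sigma$ vanishes there by
\eqref{eq:twist}.

The generic value of $\sigma$ is unramified on $\GLb_1(A)$. The complement of this group in
the affine space $A$ is the geometrically integral hypersurface $Z=\{\Nrd=0\}$. The residue
along $Z$ lies in $\CH^2(X_{k(Z)})$. This group is torsion-free, because $k(Z)$ splits $A$.
The residue vanishes over $k_s$, so it is zero. The generic value is thus unramified on an
affine space, hence constant, and $\sigma=0$.
\end{proof}

Let $A'$ be a central simple $k$-algebra of degree $m+1>1$, and let $Y=\SB(A')$. Put
\[
 T(A')=\coker\Bigl[\bigoplus_{x\in G^{(1)}}A^m(Y_{k(x)},K_{m+1})\longrightarrow
 \bigoplus_{x\in G^{(2)}}\CH_0(Y_{k(x)})\Bigr].
\]

\begin{lemma}\label{lem:T}
The following statements hold.
\begin{enumerate}[(i)]
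\item $T(A)=0$.
\item $T(A')$ is killed by $\overline{\ind(A')}$.
\item $\CH^3(G)$ has order at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We argue as in \cite[Prop.~8.2]{BM}. Take $Y=X$. A cycle of codimension $m+2$ on
$G\times X$ projects to codimension at least $2$ in $G$. Taking its fibres over $G^{(2)}$
defines a surjection $\CH^{m+2}(G\times X)\to T(A)$. By \eqref{eq:suslin}, the first group
is $\CH^{m+2}(X)=0$.

(ii) As $G$ is simply connected, equivariant $K_0$ surjects onto ordinary $K_0$ for every
smooth $G$-variety \cite{Mer2}. Applied to $G\times Y$, this shows that
$K_0(Y)\to K_0(G\times Y)$ is onto. By Quillen's computation of the $K$-theory of
Severi--Brauer schemes, $K_0(G)=\Z$ and $K_0(A'\otimes k[G])=K_0(A')$.

Let $K_*^{A'}$ be the cycle module $F\mapsto K_*(A'_F)$. The natural maps
$A^m(Y_F,K_{m+i})\to K_i(A'_F)$ commute with residues, and they are isomorphisms for
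$i=0,1$ (\cite{MS}; see \cite[\S5]{BM}). So $T(A')=A^2(G,K_2^{A'})$. The topological
filtration of $K_0(A'\otimes k[G])$ is trivial. Hence the BGQ differential
\[
 A^0(G,K_1^{A'})\longrightarrow T(A')
\]
is surjective. It vanishes on constants.

Let $y\in A^0(G,K_1^{A'})$. Then $\Nrd(y)$ is a unit on $G$, so it is constant. If we
subtract from $y$ its value at $1\in G$, we therefore obtain an element of
$\SK_1(A'_{k(G)})$. We conclude by Lemma \ref{lem:index}(ii).

(iii) We have $K_0(G)=\Z$ and $A^0(G,K_1)=k^\times$. So the BGQ differential
$A^1(G,K_2)\to\CH^3(G)$ is onto, and $\CH^3(G)$ is cyclic. By Riemann--Roch without
denominators, it is killed by $2$.
\end{proof}

\begin{prop}\label{prop:cyclic}
If $\ell^2\nmid\ind(A^{\otimes\ell})$, then $J(A)\{\ell\}$ is cyclic and killed by $t$.
The same is therefore true of $I(A)\{\ell\}$.
\end{prop}

\begin{proof}
We localise all groups at $\ell$. Consider the spectral sequence \cite[Cor.~8.2]{Ros}
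\[
 E_1^{r,i}=\bigoplus_{x\in G^{(r)}}A^i(X_{k(x)},K_{3-r})\Longrightarrow
 A^{r+i}(G\times X,K_3).
\]
Taking generic values embeds $J(A)$ in $E_2^{0,2}$. The differentials leaving this term go
to $E_2^{2,1}$ and to a quotient of $E_2^{3,0}=\CH^3(G)$.

We first show that $E_2^{2,1}=0$. This group is a quotient of
$\bigoplus_{x\in G^{(2)}}\Pic(X_{k(x)})$. Let $i\in\{1,\ell,\ell^2\}$ and
$Y=\SB(A^{\otimes i})$, with geometric hyperplane class $h'$. The divisor class $ih-h'$ on
$Y\times X$ is defined over $k$. As a correspondence, it induces a morphism of cycle
modules
\[
 A^{\dim Y}(Y_F,K_{\dim Y+*})\longrightarrow A^1(X_F,K_{1+*}),
\]
and so a map $T(A^{\otimes i})\to E_2^{2,1}$. It sends a zero-cycle of degree $m$ to $mih$.

By hypothesis, the $\ell$-part of $\per(A_F)$ is one of our three numbers $i$, for every
$F$. For that $i$, the variety $Y_F$ has a zero-cycle of degree prime to $\ell$. Its image
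generates $\Pic(X_F)$. So the three groups $T(A^{\otimes i})$ together surject onto
$E_2^{2,1}$. They vanish by Lemma \ref{lem:T}.

Next, \eqref{eq:suslin} shows that $A^2(G\times X,K_3)$ is generated by $A^2(X,K_3)$, by
$\theta\cdot\Pic(X)$ and by $c_3(\xi_X)$. The classes in $\theta\cdot\Pic(X)$ vanish on the
generic fibre. So an invariant whose generic value is a permanent cycle is a multiple of
$\gamma$. By Lemma \ref{lem:T}(iii), the multiples of $\gamma$ have index at most $2$ in
$J(A)$.

For odd $\ell$, it follows that $\gamma$ generates $J(A)$. For $\ell=2$, we have
$\gamma\in2J(A)$, so $J(A)/2J(A)$ has order at most $2$. As $J(A)$ has finite exponent, it
is again cyclic. In both cases it is killed by $2e$, by Lemma \ref{lem:period}, and by
$\overline n$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(i) Suppose that $\ell^2\mid n$ and $\rho_A\in\ell I(A)$. By Lemma \ref{lem:index}(iii), we
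may assume that $A$ is a division algebra of degree $\ell^2$ and period $\ell$. Then $\ell$
kills $I(A)$, so $\rho_A=0$.

For odd $\ell$, this contradicts Proposition \ref{prop:boundary} and Theorem \ref{thm:obs}.

For $\ell=2$, the algebra $A$ is a biquaternion algebra, and $\SKb_1(A)\ne0$ by
\cite{Mer3}. In characteristic $0$, the invariant $\rho_A$ is injective \cite{Sus4}. It is
then injective in characteristic $p$ as well, by the construction of $\spe$ and Platonov's
isomorphism $\SK_1(B_{K'})\cong\SK_1(A_{k'})$ \cite[Cor.~3.3 and \S5.2]{Wou1}. This is
again a contradiction.

If $n$ is square-free, $I(A)=0$ by Wang's theorem.

(ii) If $\ell^2\nmid n$, then $I(A)\{\ell\}=0$. Otherwise it is cyclic and killed by $t$, by
Proposition \ref{prop:cyclic}. By (i), the $\ell$-primary component of $\rho_A$ is not
divisible by $\ell$, so it is a generator.

(iii) We prove the following more precise statement:
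\begin{equation}\label{eq:order}
 \text{if }\ell^2\nmid t,\text{ then }\ell^2\nmid\ind(A^{\otimes\ell})\text{ and }
 I(A)\{\ell\}\text{ has order }\ell^{v_\ell(t)} .
\end{equation}
Indeed, $\ell^2\nmid t$ implies that $v_\ell(e)\le1$ or $v_\ell(n)\le2$. In the first case,
$\ind(A^{\otimes\ell})$ is prime to $\ell$. In the second, it is not divisible by $\ell^2$,
by Lemma \ref{lem:index}(ii). So (ii) applies. Moreover, $\ell\mid t$ if and only if
$\ell^2\mid n$, and then $I(A)\{\ell\}\ne0$ by (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For every $i$, the algebras $A^{\otimes i}$ and $B_K^{\otimes i}$ have the same index. So
the hypotheses and the number $t$ are the same for $A$ and for $B_K$. Recall also that
$\spe(\rho_{B_K})=\rho_A$.

Part (ii) now follows from Theorem \ref{thm:B}(ii). If $\ell^2\nmid t$, the two
$\ell$-primary components have the same finite order by \eqref{eq:order}, and this gives
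(i).

For (iii), we may fix a prime $\ell$ with $a=v_\ell(n)\ge3$. Choose $k'/k$ as in Lemma
\ref{lem:index}(i) with $b=2$, and let $K'/K$ be the corresponding unramified extension. By
corestriction, an $\ell$-primary invariant that vanishes over $k'$, or over $K'$, is killed
by $\ell^{a-2}$.

If $\sigma\in I(B_K)\{\ell\}$ and $\spe(\sigma)=0$, then $\sigma$ vanishes over $K'$ by (i).
So $\ell^{a-2}\sigma=0$. If $\sigma\in I(A)\{\ell\}$, Theorem \ref{thm:B}(iii) shows that
over $k'$ it agrees with a multiple of the $\ell$-primary component of $\rho_A$. So
$\ell^{a-2}\sigma$ is a multiple of $\rho_A$, and it lies in the image of $\spe$.
\end{proof}

\section{Final remarks}\label{sec:rem}

\subsection{Suslin's conjecture}

Theorem \ref{thm:B}(i) implies that $\SKb_1(A)\ne0$ whenever $n$ is not square-free. The
argument does not use the main theorem of \cite{BM}, and it includes the case where the
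characteristic divides $n$. In \cite[\S5.2]{Wou1} it is asked whether the conjecture, or its
strong form, can be transferred between characteristic $0$ and characteristic $p$. Both
forms hold in every characteristic. In particular, the converse of
\cite[Prop.~5.4]{Wou1} is true.

\subsection{What is left open}

When $\ell^2\mid t$, we have determined neither the order of $I(A)\{\ell\}$ nor whether
$\spe$ is bijective on this component. For example, let $A$ have period $2$ and index at
least $8$. Our results show that $I(A)$ is generated by $\rho_A$ and has order $2$ or $4$, so
that $\spe$ is onto with kernel of order at most $2$. For odd $\ell$, the first undecided
case is that of index $\ell^3$ and period $\ell^2$.

The obstruction of Section \ref{sec:obs} takes values in an $\Fl$-vector space, so it cannot
detect $\ell\rho_A$. If $I(A)$ were always cyclic of order $t$, then Theorem \ref{thm:B}(i)
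would make $\spe$ an isomorphism for every central simple algebra. We do not know whether
this is the case.

\end{document}
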